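\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\bH}{\mathbf H}
\newcommand{\fB}{\mathfrak B}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Hc}{H}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\PSL}{PSL}

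\title{The Hasse norm principle for number fields of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Order the degree $n$ extensions of a number field by discriminant. For all sufficiently large $n$ we prove that the Hasse norm principle and weak approximation for the norm one torus hold for $100\%$ of them, provided that the Hasse norm principle never fails in a degree properly dividing $n$. The finitely many remaining $n$ are deduced from uniform Bombieri--Lang. If the number of fields grows linearly, as conjectured, then the proviso is necessary, and in almost every degree a positive proportion of fields fail the principle. We also show unconditionally that the number of octic failures is asymptotic to $cX$ with $c>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An extension of number fields $K/k$ satisfies the \emph{Hasse norm principle} (HNP) if every element of $k^*$ that is everywhere locally a norm from $K$ is a global norm. The obstruction is the knot group
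\[\mathfrak K(K/k)=(k^*\cap N_{K/k}\mathbb A_K^*)/N_{K/k}K^*.\]
Its companion is the defect $A(T)$ of weak approximation for the torus $T=R^1_{K/k}\mathbb G_m$. This paper asks how often these groups vanish as $K$ runs over all extensions of $k$ of a given degree $n$, ordered by the norm $\Delta(K/k)$ of the relative discriminant.

For a fixed Galois group, such questions have been answered for abelian groups \cite{FLN,KR} and for $S_4$ and $S_5$ \cite{NV}; see \cite{DNTW} for a recent overview and for $A_4$ over function fields. For a fixed degree, Macedo and Newton \cite[Theorem 1.11]{MN} showed that both principles hold for $100\%$ of extensions when $n\le15$ and $n\ne8,12$, assuming the weak Malle conjecture
\[X^{1/\alpha(G)}\ll N(k,G,X)\ll X^{1/\alpha(G)+\epsilon}.\]
Here $N(k,G,X)$ counts the extensions with Galois group $G\le S_n$ and $\Delta(K/k)\le X$, and $\alpha(G)$ is the least index of a non-identity element of $G$. Their proof is a computation, one degree at a time, and it leaves degrees $8$ and $12$ open.

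We give a criterion for general $n$, and we do not assume Malle's conjecture. Call an integer $d$ \emph{bad} if the HNP fails for at least one degree $d$ extension of number fields. Primes are not bad \cite{Bar}. Squares of primes are bad, and so is $p\ell$ if $p,\ell$ are odd primes with $\ell\mid p-1$.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Suppose that $n\ge n_0$ and that no proper divisor of $n$ is bad. Then, for every number field $k$, only $O(X^{2/5})$ degree $n$ extensions with $\Delta(K/k)\le X$ fail the HNP or weak approximation. In particular, both principles hold for $100\%$ of the degree $n$ extensions of $k$.
\end{theorem}

The next result shows that the condition on divisors is the right one. Let $N(k,n,X)$ count all degree $n$ extensions with $\Delta(K/k)\le X$. A conjecture attributed to Linnik (see \cite{EV}) predicts that
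\begin{equation}\label{linnik}
N(k,n,X)\asymp X\qquad\text{for all $k$ and all $n\ge2$.}
\end{equation}

\begin{theorem}\label{converse}
Let $d$ be a proper divisor of $n$, and suppose that the HNP fails for some degree $d$ extension of $k$.
\begin{enumerate}[label=(\roman*)]
\item If $n/d$ is divisible by $2$, $3$ or $5$, then the HNP fails for $\gg X$ degree $n$ extensions with $\Delta(K/k)\le X$.
\item If \eqref{linnik} holds, then the HNP fails for a positive proportion of the degree $n$ extensions of $k$.
\end{enumerate}
\end{theorem}

Thus, granting \eqref{linnik}, for $n\ge n_0$ the HNP holds for $100\%$ of the degree $n$ extensions of every number field if and only if $n$ has no bad proper divisor. The degrees treated in \cite{MN} turn out to be atypical.

\begin{corollary}\label{almostall}
For every $k$, the integers $n$ having a divisor $d$ as in Theorem~\ref{converse} have density $1$. They include $8$, $12$ and every other proper multiple of the square of a prime.
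\end{corollary}

In the first of these degrees we obtain an asymptotic formula.

\begin{theorem}\label{octic}
For every number field $k$ there are $c_1,c_2>0$ such that the numbers of octic extensions with $\Delta(K/k)\le X$ failing the HNP and failing weak approximation are asymptotic to $c_1X$ and $c_2X$, respectively.
\end{theorem}

The proof of Theorem~\ref{main} has two parts. We first show that a Galois group responsible for a failure has very small order, apart from a possible normal $p$-subgroup. This uses the classification of finite simple groups. The closest earlier work is that of Oki, who treats groups with a normal Sylow subgroup \cite{Oki1} and degree $p^2$ \cite{Oki2}. We must then compare the number of such extensions with the lower bound
\begin{equation}\label{lower}
N(k,n,X)\gg X^{1/2+1/n^2}
\end{equation}
of Ellenberg and Venkatesh \cite[Theorem 1.1]{EV}. Lemke Oliver's bounds \cite{LO} are too weak for this: for $\PSL_2(q)$ in degree $q+1$ they give a constant exponent larger than $1$. We use the following estimate instead.

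\begin{theorem}\label{count}
There is an absolute constant $C$ such that $N(k,G,X)\ll X^{C(\log|G|)^3/\sqrt n}$ for every number field $k$ and every transitive $G\le S_n$.
\end{theorem}

As in \cite{EV,LO}, we evaluate $G$-invariant polynomials at short algebraic integers. We combine this with Heath-Brown's $p$-adic determinant method \cite{HB}, and with a law of large numbers for weights of monomials of the kind used by Faltings and W\"ustholz \cite{FW}.

We have not computed $n_0$, and the method does not reach the degrees below it. They can be handled by the following statement.
\begin{itemize}
\item[(BL)] Given $k,N,\delta$, there is $\delta'$ such that, for every geometrically integral $W\subset\mathbb P^N_k$ of general type, positive dimension and degree at most $\delta$, the set $W(k)$ lies on a hypersurface of degree at most $\delta'$ not containing $W$.
\end{itemize}
This is the uniform Bombieri--Lang conjecture. Ben-Porath \cite{BP} reports that it has been proved by Alp\"oge et al., and applies it to quotients $\mathbb A^n/G$ to count polynomials. We borrow that idea. As we have not examined the proof of (BL), we keep it as an explicit hypothesis. It is used only in the next theorem.

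\begin{theorem}\label{alln}
If \textup{(BL)} holds, then Theorem~\ref{main} is true for every $n$, with $X^{1/2+\epsilon}$ in place of $X^{2/5}$.
\end{theorem}

\subsection{Structure of the paper}
Section~\ref{prelim} describes the obstruction in terms of characters. Section~\ref{sub} proves Theorem~\ref{converse} and Corollary~\ref{almostall}. Section~\ref{groups} contains the group theory, and Section~\ref{counting} proves Theorems~\ref{count} and~\ref{main}. Section~\ref{small} proves Theorems~\ref{octic} and~\ref{alln}.

\subsection{Notation}
Extensions are counted as subfields of $\overline k$, and $\Gamma_k$ is the absolute Galois group. The Galois group of $K/k$ is the image of $\Gamma_k$ in the symmetric group on $\Omega=\Hom_k(K,\overline k)$. For each place $v$ we fix an embedding $\overline k\to\overline k_v$. For finite $v$, the residue field of $k_v$ has size $q_v$ and a uniformiser has valuation $1$. The index $\ind(g)$ of $g\in S_n$ is $n$ minus the number of its orbits. At a prime not dividing $n!$, the exponent of the discriminant is the index of a generator of inertia; at the other primes it is bounded. Implied constants may depend on $k$, $n$ and $\epsilon$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

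\section{Preliminaries on norm one tori}\label{prelim}

Let a profinite group $\Gamma$ act on a finite set $\Omega$, and let $J_\Omega$ be the module of functions $\Omega\to\Z$ modulo constants. By Shapiro's lemma, $\Hc^2(\Gamma,\Z^\Omega)$ is the group of \emph{families} $\chi=(\chi_\omega)_{\omega\in\Omega}$ of characters $\chi_\omega:\Gamma_\omega\to\Q/\Z$ satisfying $\chi_{g\omega}(ghg^{-1})=\chi_\omega(h)$. There is an exact sequence
\begin{equation}\label{seq}
\Hom(\Gamma,\Q/\Z)\to\Hc^2(\Gamma,\Z^\Omega)\to\Hc^2(\Gamma,J_\Omega)\to\Hc^3(\Gamma,\Z).
\end{equation}
A family is \emph{trivial} if it comes from a character of $\Gamma$.

Let $\Sha(\Gamma,\Omega)\subset\Hc^2(\Gamma,J_\Omega)$ consist of the classes that vanish on all procyclic subgroups. By inflation, it depends only on the image of $\Gamma$ in the symmetric group. A family maps into $\Sha(\Gamma,\Omega)$ if and only if for every $g\in\Gamma$ there is $a\in\Q/\Z$ such that
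\begin{equation}\label{loc}
\chi_\omega(g^s)=sa\qquad\text{whenever }g^s\omega=\omega.
\end{equation}
In particular, such a family satisfies
\begin{equation}\label{agree}
\chi_\omega=\chi_{\omega'}\quad\text{on }\Gamma_\omega\cap\Gamma_{\omega'}\quad\text{for all }\omega,\omega'.
\end{equation}

For an extension $K/k$ put $\fB(K/k)=\Sha(\Gamma_k,\Omega)$. Since $\Hc^3(\Gamma_k,\Z)=0$ by a theorem of Tate, each of its elements comes from a family.

\begin{theorem}[Voskresenski\u\i, Colliot-Th\'el\`ene--Sansuc, Tate]\label{vosk}
The classes in $\fB(K/k)$ that vanish on all decomposition groups form a subgroup dual to $\mathfrak K(K/k)$, and the quotient is dual to $A(T)$. Hence $\fB(K/k)=0$ if and only if the HNP and weak approximation both hold.
\end{theorem}
\begin{proof}
See \cite[Theorems 2.1--2.3 and Proposition 2.4]{MN}.
\end{proof}

\begin{proposition}[Macedo--Newton]\label{facts}
Let a finite group $G$ act transitively on $\Omega$, with point stabiliser $H$.
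\begin{enumerate}[label=(\roman*)]
\item $\Sha(G,\Omega)$ is killed by $|\Omega|$. If it is non-zero, then $|\Omega|$ is bad.
\item If $\Delta$ is a system of blocks of size prime to $p$, then $\Sha(G,\Omega)$ and $\Sha(G,\Delta)$ have isomorphic $p$-primary parts.
\item Let $\Phi^G(H)$ be generated by the elements $h_1^{-1}h_2$ with $h_1,h_2\in H$ conjugate in $G$. The dual of $\Sha(G,\Omega)$ surjects onto $(H\cap[G,G])/\Phi^G(H)$. This is an isomorphism if $G\cong A_m$ with $m\ge8$ and $|H|$ is even.
\end{enumerate}
\end{proposition}
\begin{proof}
See \cite{MN}: Lemma 2.6 and Theorem 1.12 for (i), Theorem 3.3 for (ii), and Theorems 1.1 and 1.3 for (iii).
\end{proof}

\begin{lemma}\label{transfer}
Let a finite group $G$ act transitively on a set $\Delta$ of size prime to $p$. A family $(\chi_B)_{B\in\Delta}$ of $p$-power order satisfying \eqref{agree} comes from a unique character of $G$ of $p$-power order. It suffices to check \eqref{agree} on $p$-elements.
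\end{lemma}
\begin{proof}
By the double coset formula and \eqref{agree}, the corestriction of $\chi_B$ to $G$ restricts to $|\Delta|\chi_B$ on $G_B$. A character of $p$-power order is determined by its values on a Sylow $p$-subgroup, which gives the other assertions.
\end{proof}

\section{Failures inherited from subextensions}\label{sub}

For $k\subset F\subset K$, pulling back functions gives a map $\iota:\fB(F/k)\to\fB(K/k)$, which restricts each character of a family to a smaller stabiliser. It commutes with restriction to decomposition groups. So if $\iota$ is injective and the HNP fails for $F/k$, then it fails for $K/k$. Recall that a transitive group containing a transposition is a wreath product $S_m\wr Q$ with $m\ge2$.

\begin{lemma}\label{inherit}
\begin{enumerate}[label=(\roman*)]
\item If $K/F$ has no non-trivial abelian subextension, then $\iota$ is injective.
\item If $K/k$ has Galois group $S_m\wr Q$ and $F$ corresponds to its blocks of size $m$, then $\iota$ is an isomorphism.
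\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{seq}, a class in the kernel of $\iota$ is represented by a character of $\Gamma_F$ that vanishes on $\Gamma_K$. This proves (i).

In (ii), if $F=k$ then $\fB(K/k)=0$ by \cite{VK}, so suppose that there are at least two blocks. Write $\Gamma=\Gamma_k$. For a block $B$, let $\Gamma^B$ consist of the elements fixing every point outside $B$. Suppose that $(\chi_B)$ satisfies \eqref{agree} and that $\chi_B$ vanishes on $\Gamma_\omega$ for $\omega\in B$. For $x\in\Gamma^B$ and $B'\ne B$ we get $\chi_B(x)=\chi_{B'}(x)=0$. As $\Gamma_B=\Gamma^B\Gamma_\omega$, we have $\chi_B=0$. Thus $\iota$ is injective.

Now let $(\chi_\omega)$ satisfy \eqref{loc}. By \eqref{agree}, the $\chi_\omega$ with $\omega\notin B$ have a common restriction $\theta_B$ to $\Gamma^B$, and it is $\Gamma_B$-invariant. The $\theta_B$ coincide on the kernel $\Gamma_0$ of the action on $\Omega$. By invariance they vanish on $[\Gamma^B,\Gamma^{B'}]\subset\Gamma_0$ for $B\ne B'$. They therefore combine to a $\Gamma$-invariant character $\theta$ of $\Gamma_1=\prod_B\Gamma^B$, and $\theta=\chi_\omega$ on $\Gamma_1\cap\Gamma_\omega$ by \eqref{agree}. For $\omega\in B$, let $\chi_B$ be the character of $\Gamma_B=\Gamma_1\Gamma_\omega$ extending $\theta$ and $\chi_\omega$.

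It remains to check \eqref{loc} for $(\chi_B)$. Given $g$, choose $x\in\Gamma_1$ such that each cycle of $xg$ on the blocks lifts to a cycle of the same length on $\Omega$. Then \eqref{loc} holds for $xg$. It follows for $g$, because $\chi_B((xg)^s)=s\theta(x)+\chi_B(g^s)$.
\end{proof}

\begin{lemma}\label{quad}
Let $[F:k]\le n$ and $D=\Delta(F/k)$. There are $O(D^{1/2+\epsilon}Y)$ quadratic extensions $K/F$ with $\Delta(K/F)\le Y$. For all but $O(D^{1/2+\epsilon}Y^{1/2+\epsilon})$ of them, the Galois group of $K/k$ contains a transposition.
\end{lemma}
\begin{proof}
We follow Kl\"uners \cite{Kl}. Each ideal of $F$ is the discriminant of $O(|\mathrm{Cl}_F[2]|)=O(D^{1/2+\epsilon})$ quadratic extensions, and $F$ has $O(D^\epsilon Y)$ ideals of norm at most $Y$. If there is no transposition, then the integer $\Delta(K/F)$ is squarefull away from $(2n)!D$, which leaves $O(D^\epsilon Y^{1/2+\epsilon})$ ideals.
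\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Suppose that the HNP fails for $F/k$, and let $m$ be prime. For odd $m$ there are $O_F(X^{1/2+\epsilon})$ cyclic degree $m$ extensions of $F$ with discriminant of norm at most $X$. So, for every prime $m$, Lemmas~\ref{inherit} and~\ref{quad} show that $K/k$ fails the HNP for all but $O_F(X^{1/2+\epsilon})$ of the degree $m$ extensions $K/F$ with $\Delta(K/k)\le X$. They also show that at least one such $K$ fails it.

Fix a prime $m\mid n/d$. Climbing in steps of prime degree, we find $F/k$ of degree $n/m$ failing the HNP. We have $N(F,m,X)\gg X$ for $m\le5$ by \cite{DW,BSW}, and for all $m$ under \eqref{linnik}. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{almostall}]
Every finite solvable group is the Galois group of an extension of $\Q$ with all decomposition groups cyclic \cite{Sonn}. Applying this to a high power of a solvable group $G$, we find such a $G$-extension that is linearly disjoint from $k$. So the HNP fails over $k$ in degree $|\Omega|$ whenever $G$ is solvable and $\Sha(G,\Omega)\ne0$.

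This applies to $C_p^2$ acting regularly, for which $\Sha(G,\Omega)=\Hc^3(G,\Z)\ne0$. Next, as in \cite{Oki1}, let $\ell$ be an odd prime dividing $p-1$, and let $\zeta\in\F_p^*$ have order $\ell$. Take $G=\F_p^2\rtimes\langle\mathrm{diag}(\zeta,\zeta^2)\rangle$ and $H=\langle(1,1)\rangle$, of index $p\ell$. Then $H\subset[G,G]$ and $\Phi^G(H)=1$, so $\Sha(G,G/H)\ne0$ by Proposition~\ref{facts}(iii). Finally, $\sum1/\ell$ diverges, and so does $\sum_{p\equiv1\,(\ell)}1/p$ for each $\ell$. Hence almost every $n$ is a proper multiple of some such $p\ell$.
\end{proof}

\section{Galois groups in minimal bad degrees}\label{groups}

\begin{proposition}\label{structure}
Let $n$ be sufficiently large, with no bad proper divisor. Let $G$ be a transitive permutation group on a set $\Omega$ of size $n$, with $\Sha(G,\Omega)\ne0$. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\log|G|\le n^{1/10}$.
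\item There is a system of blocks of prime size $p$, with kernel $M$, such that $\log|G/M|\le n^{1/10}$, the stabiliser of a block acts on it as $C_p$, and non-identity elements of $M$ have index at least $3$.
\end{enumerate}
\end{proposition}

Squares of primes are bad, so $n$ is squarefree or equal to some $p^2$. Oki \cite{Oki2} shows that a failure of the HNP in degree $p^2$ forces the Galois group to be $C_p^2\rtimes G'$ with $G'\le\mathrm{SL}_2(\F_p)$. By \cite[Theorem 1.12]{MN}, our $G$ does occur for a failure, so (i) holds if $n=p^2$. For the rest of this section $n$ is squarefree.

Call $m$ \emph{large} if $m>n^{1/20}$. We use two standard facts, valid for sufficiently large $n$.
\begin{enumerate}[label=(F\arabic*)]
\item Let $Q$ be a primitive group of degree at most $n$ that is simple or has squarefree degree. Then either $\log|Q|\le n^{1/20}\log n$, or $Q$ is $A_m$ or $S_m$ with $m$ large, acting on $j$-subsets for some $j\le20$. This follows from \cite[Theorem 1.1]{Mar}.
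\item If $m$ is large and $U\le A_m$ has index at most $n$, then $U$ stabilises a set $J$ of at most $20$ letters and contains its pointwise stabiliser $A_{(J)}$ \cite[Theorem 5.2A]{DM}. The set $J$ is determined by $U$.
\end{enumerate}

\subsection{Characters of block stabilisers}
Fix a class $\xi\in\Sha(G,\Omega)$ of prime order $p$. By Proposition~\ref{facts}(i) and (ii),
\begin{equation}\label{blocks}
\text{every block with more than one point has size divisible by $p$.}
\end{equation}
Since $n$ is squarefree, the number of such blocks in a system, or inside a larger block, is prime to $p$. A $p$-element permuting them therefore fixes one.

Let $B$ be a block with $1<|B|<n$. The image of $\xi$ in $\Hc^2(G_B,J_B)$ lies in $\Sha(G_B,B)$, which is zero because $|B|$ is not bad. As $p\nmid[G:G_B]$, the image of $\xi$ in $\Hc^3(G,\Z)$ vanishes. So whenever $G$ is imprimitive, $\xi$ comes from a non-trivial family $(\chi_\omega)$ of $p$-power order satisfying \eqref{agree}. Moreover, for each such $B$, the $\chi_\omega$ with $\omega\in B$ extend to a single character $\chi_B$ of $G_B$ of $p$-power order. Its conjugates form a family on the system of blocks. By Lemma~\ref{transfer},
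\begin{equation}\label{disagree}
\text{no such family $(\chi_B)$ satisfies \eqref{agree} on $p$-elements.}
\end{equation}

\subsection{Components}
Let $E$ be the product of the components of $G$, that is, of its subnormal quasisimple subgroups. Distinct components commute.

\begin{lemma}\label{nofix}
No component has a fixed point, and there are at most $\log_2n$ components.
\end{lemma}
\begin{proof}
Suppose that $E\ne1$, and let $B$ be an $E$-orbit. The product of the components whose orbits on $B$ have size prime to $p$ is normal in $G_B$. Its orbits on $B$ are blocks of size prime to $p$, so it acts trivially on $B$ by \eqref{blocks}. Let $I(B)$ be the set of components acting non-trivially on $B$. We have shown that their orbits on $B$ have size divisible by $p$.

The union $S$ of the orbits $B'$ with $I(B')=I(B)$ is a block. Suppose that $S\ne\Omega$, and let $g$ be a $p$-element stabilising two distinct blocks $S,S'$ of this system. Then $g$ stabilises $E$-orbits $B\subset S$ and $B'\subset S'$. Since $|I(B)|=|I(B')|$, the product $N$ of the components in $I(B)\setminus I(B')$ is non-trivial. It is normalised by $g$, and its number of orbits on $B$ is prime to $p$. So $xg$ fixes a point of $B$ for some $x\in N$, and $x$ acts trivially on $B'$. Choose $x'$ symmetrically. Then $xx'g$ fixes a point in each of $B$ and $B'$. Characters vanish on the perfect group $E$, so \eqref{agree} gives $\chi_S(g)=\chi_{S'}(g)$. This contradicts \eqref{disagree}. Hence $S=\Omega$, and no component has a fixed point.

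List the components as $T_1,T_2,\dots$. If $T_{i+1}$ preserved an orbit of $T_1\cdots T_i$, it would act on it semiregularly. Its image would have squarefree order, hence be solvable, hence be trivial. This is impossible, so the orbits of $T_1\cdots T_i$ at least double at each step.
\end{proof}

\begin{lemma}\label{noalt}
No component $T$ has $T/Z(T)\cong A_m$ with $m$ large.
\end{lemma}
\begin{proof}
Suppose otherwise. By (F2) and Lemma~\ref{nofix}, each $\omega$ determines a non-empty set $J(\omega)$ of at most $20$ letters. The double cover of $A_m$ does not split over $A_{m-20}$, so $Z(T)$ fixes every point and $T\cong A_m$. If $T'\ne T$ were a conjugate of $T$, then the size of a $TT'$-orbit, which divides $n$, would be divisible by $\binom mj\binom m{j'}$ with $1\le j,j'\le20$. Both factors are multiples of $m/\gcd(m,jj')>1$, which is impossible. So $T$ is normal in $G$, and $\omega\mapsto J(\omega)$ is equivariant for the map $G\to\Aut(T)=S_m$.

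Suppose that $T$ is intransitive, and let $g$ stabilise two $T$-orbits $B,B'$. Pick $\omega\in B$ and $\omega'\in B'$ with $J(\omega)\cap J(\omega')=\emptyset$. Write $g\omega=t\omega$ and $g\omega'=t'\omega'$ with $t,t'\in T$. The sets $tJ(\omega)$ and $t'J(\omega')$ are disjoint, so some $t''\in T$ agrees with $t$ on $J(\omega)$ and with $t'$ on $J(\omega')$. Then $t''^{-1}g$ fixes $\omega$ and $\omega'$. Hence $\chi_B(g)=\chi_{B'}(g)$, contradicting \eqref{disagree}.

Suppose that $T$ is transitive. Then $J_\Omega^T=0$, and $\Hc^1(T,J_\Omega)=0$ because $T$ is perfect. By inflation-restriction, $\Sha(G,\Omega)$ injects into $\Sha(T,\Omega)$, which is dual to $T_\omega/\Phi^T(T_\omega)$ by Proposition~\ref{facts}(iii). The group $\Phi^T(T_\omega)$ contains the perfect group $A_{(J(\omega))}$. Modulo this subgroup, any element of $T_\omega$ is represented by one that moves at most $22$ letters, and that is therefore $T$-conjugate into $A_{(J(\omega))}$. So $\Sha(T,\Omega)=0$, a contradiction.
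\end{proof}

\subsection{The Fitting subgroup}
By \eqref{blocks}, the Fitting subgroup $M$ of $G$ is a $p$-group. Its orbits have size $1$ or $p$, so it is elementary abelian.

\begin{proof}[Proof of Proposition~\ref{structure}]
The centraliser of the generalised Fitting subgroup $ME$ lies in $M$, so $|G|\le|M|\,|\Aut M|\,|\Aut E|$. Simple groups are $2$-generated, so Lemmas~\ref{nofix} and~\ref{noalt} and (F1) give $\log|\Aut E|\le Cn^{1/20}(\log n)^2$. If $M$ has rank at most $2$, then (i) follows.

Suppose that $M$ has rank at least $3$. Let $\Delta$ be its set of orbits. For $B\in\Delta$, let $M(B)$ be the hyperplane of $M$ that acts trivially on $B$. These hyperplanes have trivial intersection.

\emph{Step 1: normalising the family.} By \eqref{agree}, the $\chi_\omega$ define characters of the hyperplanes $M(B)$ that agree on pairwise intersections. Take three independent hyperplanes $M_1,M_2,M_3$ among them, and let $\theta$ be the character of $M$ that matches on $M_1$ and $M_2$. A hyperplane not containing $M_1\cap M_2$ is spanned by its intersections with $M_1$ and $M_2$, so $\theta$ matches on it. In particular $\theta$ matches on $M_3$, and the same argument with $M_1,M_3$ deals with the remaining hyperplanes. Being unique, $\theta$ is $G$-invariant.

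For $\omega\in B$, define $\chi_B$ on $G_B=MG_\omega$ by $\theta$ and $\chi_\omega$. Its corestriction to $G$ restricts to $|\Delta|\theta$ on $M$. After subtracting a character of $G$, we may therefore assume that each $\chi_B$ vanishes on $M$.

The union of the $B'$ with $M(B')=M(B)$ is a proper block. Call these blocks \emph{superblocks}. If $B,B'$ lie in different superblocks, then $M$ is transitive on $B\times B'$, and so
\begin{equation}\label{far}
\chi_B=\chi_{B'}\quad\text{on }G_B\cap G_{B'}.
\end{equation}
By \eqref{disagree} there are $B_1,B_2$ in one superblock $S$, and $g\in G_{B_1}\cap G_{B_2}$, with
\begin{equation}\label{near}
\chi_{B_1}(g)\ne\chi_{B_2}(g).
\end{equation}

\emph{Step 2: $G$ is primitive on the superblocks.} Let $O$ be a proper block containing $S$. For $B\subset O$ put $t_B=\chi_B-\chi_O$, a character of $G_B$. It vanishes on $G_\omega$ for $\omega\in B$. It is non-zero by \eqref{near}, since the $t_B$ are conjugate. Hence $G_B$ acts on $B$ as $C_p$, and $t_B|_M$ has kernel $M(B)$. But $t_B|_M=-\chi_O|_M$ does not depend on $B\subset O$. So $O=S$.

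\emph{Step 3: the kernel $N$ of this action is $M$.} A $p$-element of $N$ stabilises a member of $\Delta$ in every superblock. By \eqref{far}, the restriction of $(\chi_B)$ to $N$ satisfies \eqref{agree}. Let $O'\subset S$ be an $N$-orbit. Lemma~\ref{transfer} gives a unique character $\psi$ of $N$, of $p$-power order, that agrees with $\chi_B$ for all $B\subset O'$. The kernel $N_0$ of $\psi-\chi_S|_N$ is normal in $G_{O'}$. It contains $N_\omega$ for $\omega\in O'$, and it does not contain $M$. So $[N:N_0]=p$, and the $N_0$-orbits in $O'$ are blocks of size $|O'|/p$. By \eqref{blocks}, $|O'|=p$. Thus $N$ preserves each $B$ and acts on it through $C_p$. It is a normal $p$-subgroup, so $N=M$.

\emph{Step 4: conclusion.} Apply (F1) to $G/M$. Suppose that it is $A_m$ or $S_m$ with $m$ large. By (F2), the stabilisers of $B_1$ and $B_2$ both contain some $A_{(J)}$ with $|J|\le40$, on which $\chi_{B_1}$ and $\chi_{B_2}$ vanish. So in \eqref{near} we may take $g$ to be a $p$-element moving at most $42$ letters. It then stabilises a superblock other than $S$, and a member of $\Delta$ inside it. Now \eqref{far} contradicts \eqref{near}. Hence $\log|G/M|\le n^{1/10}$.

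Finally, a superblock contains $e\ge2$ members of $\Delta$, with $p\nmid e$. A non-identity element of $M$ moves every point of some superblock, so its index is at least $(p-1)e\ge3$.
\end{proof}

\section{Counting extensions with small Galois group}\label{counting}

We prove Theorem~\ref{count}. Put $\lambda=\log|G|\ge\log n$ and $\kappa=[k:\Q]$. By \cite[Theorem 1.1]{EV} we have $N(k,n,X)\ll X^{\exp(C\sqrt{\log n})}$. We may therefore assume that $\lambda\le c\sqrt n$ with $c$ small; in particular $n$ is large.

The normal closure of an element $g\ne1$ has no fixed point and is generated by at most $\log_2|G|$ conjugates of $g$. So $g$ moves at least $n/\log_2|G|$ points, and
\begin{equation}\label{index}
\ind(g)\ge n/(3\lambda).
\end{equation}
Let $\mathcal M_d$ be the set of exponents $\mu\in\Z_{\ge0}^n$ of total degree at most $d$.

\begin{lemma}\label{conc}
Let $w_1,\dots,w_n\in[0,1]$ have sum $W>0$, and let $0<\eta\le1$. For large $d$, the proportion of $\mu\in\mathcal M_d$ with $\sum w_i\mu_i<(1-\eta)dW/n$ is at most $3\exp(-c\eta^2W)$.
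\end{lemma}
\begin{proof}
We may assume that $\eta\ge4/n$, as the claim is otherwise trivial. As $d\to\infty$, the law of $\mu/d$ tends to that of $(E_i/(E_0+\dots+E_n))_{1\le i\le n}$, where the $E_i$ are independent exponential variables of mean $1$. The event forces $\sum w_iE_i\le(1-\eta/4)W$ or $\sum E_i\ge(1+\eta/4)(n+1)$. Apply Chernoff's bound to each, using $\sum w_i^2\le W\le n$.
\end{proof}

Fix $\eta=C\lambda/\sqrt n\le1/2$, with $C$ so large that this proportion is at most $|G|^{-2}$ whenever $W\ge n/(6\lambda)$. Fix also a multiple $d$ of $4n|G|$ that is large in terms of $G$. Only finitely many weight vectors will occur, so one $d$ serves for all of them.

\subsection{Lattices with short bases}
For a surjection $\rho:\Gamma_k\to G$, let
\[V_\rho=\{x\in\overline k^{\,n}: s(x_i)=x_{\rho(s)i}\text{ for all }s\in\Gamma_k\text{ and all }i\}.\]
The first coordinate identifies $V_\rho$ with the corresponding degree $n$ field $K$. A vector with distinct coordinates determines $\rho$. A $G$-invariant polynomial over $k$ takes values in $k$ on $V_\rho$. Write $\|\cdot\|$ for the largest absolute value of a conjugate.

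Let $\ff$ be the product of the ramified primes not dividing $n!$, and let $D\asymp\Delta(K/k)$ be their contribution to $\Delta(K/k)$. Fix $\ff$ and the restriction of $\rho$ to $\Gamma_{k_v}$ for each $v\mid\ff$. By \eqref{index} there are $O(X^{3\lambda/n+\epsilon})$ ways to do so. It suffices to bound the number of remaining $\rho$ by $O(D^{C\lambda^3/\sqrt n})$, and we may assume that $D$ is large.

Choose a prime $\fq\nmid n!\ff$ of norm $Q\asymp D^{2/n}$. Put
\[r=\lfloor n/2\rfloor,\qquad H=(D^{1/2}Q^r)^{1/n}\le D^{2/n}.\]
Choose a prime $\fl\nmid n!\ff\fq$ of norm $\ell\in[H^\eta,2H^\eta]$. At the cost of a bounded factor, fix $\rho$ at $\fq$ and $\fl$ too. For $v\mid\ff\fq\fl$, the space $V_\rho\otimes k_v\subset\overline k_v^{\,n}$ and its lattice $L_v$ of integral vectors are now independent of $\rho$. Given a subspace of codimension $r$ in $L_\fq/\fq L_\fq$, let $\Lambda_\rho$ be the lattice of integral vectors of $V_\rho$ that reduce into it.

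\begin{lemma}\label{basis}
The subspace can be chosen so that, for at least half of the $\rho$, the lattice $\Lambda_\rho$ has a $\Z$-basis of vectors with $\|x\|^\kappa\ll H$.
\end{lemma}
\begin{proof}
Choose it at random. Let $\fd$ be the different of $K/\Q$, and put $N=n\kappa$. The trace dual $\Lambda_\rho^*$ lies between $\fd^{-1}$ and $\fq^{-1}\fd^{-1}$. An element of $\fq^{-1}\fd^{-1}\setminus\fd^{-1}$ belongs to it with probability at most $Q^{r-n}$.

Consider the ball of radius $\epsilon H^{-1/\kappa}=\epsilon(D^{1/2}Q^r)^{-1/N}$. A non-zero element of a fractional ideal $\fc$ of $K$ has size at least $(N\fc)^{1/N}$, and $Q^{n-r}\ge Q^r\ge D^{2/3}$. So the ball contains no non-zero element of $\fd^{-1}$. By transference applied to $\fq\cO_K$, the successive minima of $\fq^{-1}\fd^{-1}$ are $O(Q^{-n/N})$, which is less than the radius. That lattice has covolume $\asymp Q^{-n}D^{-1/2}$, so it has $O(\epsilon^NQ^{n-r})$ points in the ball, with implied constant independent of $\epsilon$. For small $\epsilon$, with probability at least $1/2$ the ball meets $\Lambda_\rho^*$ only in $0$. Transference then gives the basis.
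\end{proof}

We discard the other $\rho$, and call $x\in\Lambda_\rho$ \emph{short} if $\|x\|^\kappa\ll H$.

\subsection{Invariants with small values}

\begin{lemma}\label{smallinv}
There are an ideal $\fa$ of $\cO_k$ prime to $\fl$, and a $k$-space $R$ of $G$-invariant polynomials of degree at most $d$, with $\dim R\ge|\mathcal M_d|/(2|G|)$ and the following property. The space $R$ is spanned by polynomials $F$ over $\cO_k$ such that, for every $\rho$ and every short $x\in\Lambda_\rho$,
\[F(x)\in\fa\qquad\text{and}\qquad\|F(x)\|^\kappa\ll\ell^{2d}N\fa.\]
\end{lemma}
\begin{proof}
For $v\mid\ff\fq$ the lattice $\Lambda_\rho\otimes\cO_v$ is independent of $\rho$. It has a basis $b_1,\dots,b_n$ in which all coordinates of $b_i$ have valuation at least $w_{v,i}\in[0,1]$, as follows. At $\fq$ we take $r$ weights equal to $1$ and the rest $0$. At $v\mid\ff$, a tame local field with ramification index $e$ and residue degree $f$ contributes $0,1/e,\dots,(e-1)/e$, each $f$ times. Then $W_v=\sum_iw_{v,i}$ is half the exponent of the discriminant. Consequently $\prod_vq_v^{W_v}=H^n$, and $W_v\ge n/(6\lambda)$ by \eqref{index}.

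Put $a_v=\lceil(1-\eta)dW_v/n\rceil\le dW_v/n$. Let $\fa$ be the ideal with these exponents, so that $N\fa\ge H^{(1-\eta)d}$.

The invariants over $\cO_k$ of degree at most $d$ form a free module of rank $m\ge|\mathcal M_d|/|G|$. For such an $F$ write $F(\sum y_ib_i)=\sum c_\mu y^\mu$. Then $c_\mu\in\cO_v$, and its valuation is at least $\sum w_{v,i}\mu_i$. By Lemma~\ref{conc}, the inequality $v(c_\mu)\ge a_v$ is automatic for all but $|\mathcal M_d|/|G|^2\le m/n$ exponents $\mu$. Imposing it on these, for every $v\mid\ff\fq$, gives a sublattice of index at most $H^{dm/n}$. Its members take values in $\fa$ on each $\Lambda_\rho$.

This sublattice has $\Z$-rank $\kappa m$ and its successive minima are $\gg1$. By Minkowski's second theorem, at least half of them are $O(H^{2d/(n\kappa)})$. Let $R$ be the $k$-span of the corresponding polynomials. Their values at short vectors satisfy
\[\|F(x)\|^\kappa\ll H^{d+2d/n}\le H^{2\eta d}N\fa\le\ell^{2d}N\fa.\qedhere\]
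\end{proof}

We also need some invariants of low degree. The use of a base below follows \cite{LO}.

\begin{lemma}\label{lowdeg}
There are algebraically independent $\varphi_1,\dots,\varphi_n\in\Z[x_1,\dots,x_n]^G$ of degree at most $d_0$, where $d_0\le C\lambda^2$.
\end{lemma}
\begin{proof}
After relabelling, the pointwise stabiliser of $\{1,\dots,b\}$ is trivial for some $b\le\log_2|G|$. Let $f=x_1x_2^2\cdots x_b^b$ and $a=(t,t^2,\dots,t^b,1,\dots,1)$, with $t$ a large integer. Then $f(a)\ge tf(ga)$ for $g\ne1$, so the matrix $(f(gha))_{g,h\in G}$ is invertible. Some combination $\psi$ of the translates of $f$ therefore has $\psi(a)=1$ and $\psi(ga)=0$ for $g\ne1$. The sum of the $G$-translates of $(x_i-a_i)\psi^2$ has differential $dx_i$ at $a$. Clear denominators.
\end{proof}

\subsection{Boxes at the prime $\fl$}
Identify $L_\fl$ with $\cO_\fl^n$, and let $\F$ be the residue field, whose characteristic is large. In these coordinates, invariants over $\cO_k$ become polynomials over $\cO_\fl$. Let $\overline R$ be the reduction of the lattice of integral polynomials in $R\otimes k_\fl$. It has the same dimension as $R$.

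Give the variable $y_i$ the weight
\[e_i=\lceil100n/(n-i+1)\rceil.\]
List the monomials by increasing weight, then by increasing degree, then lexicographically. The \emph{leading exponent} of a polynomial is that of the first monomial occurring in it. Leading exponents add under multiplication. Put $w_0=\lceil C\lambda\rceil$ with $C$ large, and
\[t_i=\frac{d(n-i+1)}{2n}\quad(i\le n-w_0),\qquad t_i=\frac d{4n|G|}\quad(i>n-w_0).\]

\begin{lemma}\label{gin}
There is a non-zero polynomial $P$ over $\F$, of degree $O(1)$, with the following property. If $a\in\F^n$ and $P(a)\ne0$, then for some $A\in\mathrm{GL}_n(\F)$ the set $\Sigma$ of leading exponents of the polynomials $F(a+Ay)$, $F\in\overline R$, contains the exponent of $y_i^t$ for all $i$ and all $0\le t\le t_i$.
\end{lemma}
\begin{proof}
The set $\Sigma$ takes its generic value wherever one Pl\"ucker coordinate is non-zero. This coordinate is a polynomial in $(a,A)$ of degree $O(1)$. Let $P$ be one of its non-zero coefficients as a polynomial in $A$. Since $\F$ is large, it is enough to treat the generic $\Sigma$.

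Homogenise with a variable $y_0$ of weight $0$. A general linear substitution is an affine one followed by one that changes only $y_0$, and the latter preserves leading exponents. So $\Sigma$ is the degree $d$ part of a generic initial ideal. This ideal is Borel-fixed, and the characteristic exceeds $d$. Hence $\Sigma$ is stable under replacing a factor $y_j$ by $y_i$ for $0\le i<j$ \cite[Theorems 15.20 and 15.23]{Eis}.

Now $\Sigma$ has density at least $1/(2|G|)$ in $\mathcal M_d$. For $i\le n-w_0$, Lemma~\ref{conc} shows that a smaller proportion of exponents have $\mu_i+\dots+\mu_n<t_i$. For $i>n-w_0$, the proportion with $\mu_n<t_i$ is at most $1/(4|G|)+o(1)$ as $d\to\infty$. In both cases some $\mu\in\Sigma$ has $\mu_i+\dots+\mu_n\ge t_i$, and stability finishes the proof.
\end{proof}

For each $\rho$ choose a short $x_\rho\in\Lambda_\rho$ such that its coordinates are distinct, the Jacobian of $\varphi=(\varphi_1,\dots,\varphi_n)$ is non-zero at $x_\rho$, and $P(x_\rho\bmod\fl)\ne0$. A combination of the basis in Lemma~\ref{basis} with bounded integer coefficients will do, because that basis spans both $\overline k^{\,n}$ and $L_\fl/\fl L_\fl$.

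On each residue class $a$ with $P(a)\ne0$, lift the coordinates $y_i$ of Lemma~\ref{gin} to $\cO_\fl$. Divide the class into \emph{boxes} according to the values of $y_i$ modulo $\fl^{e_i}$. There are at most $\ell^{\sum e_i}\le\ell^{Cn\log n}$ boxes in all.

\begin{lemma}\label{box}
Each box contains $O(H^{C\lambda^4})$ of the points $x_\rho$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of these points. Translate the coordinates so that $y_i\in\fl^{e_i}$ on the box; this does not change them modulo $\fl$. Let $\mathcal A\subset\cO_\fl^{\mathcal P}$ be the image of $\cO_\fl[y]$ under evaluation. Then $\mathcal A/\fl\mathcal A=\F[y]/\fb$ for an ideal $\fb$ containing a power of each $y_i$.

Let $\mathcal E$ be the set of exponents that are not leading exponents of elements of $\fb$. It is closed under decreasing a coordinate. The $y^\mu$ with $\mu\in\mathcal E$ form a basis of $\F[y]/\fb$, and hence of $\mathcal A$ by Nakayama's lemma. The values of a monomial of weight $U$ are divisible by $\fl^U$. Let $g(U)$ be the number of elements of $\mathcal E$ of weight less than $U$.

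\emph{Step 1: a determinant estimate.} Fix $h\ge1$. Consider a set of invariants over $\cO_k$ whose values on $\mathcal P$ lie in an ideal $\fc$ prime to $\fl$ and satisfy $\|F(x)\|^\kappa\ll\ell^hN\fc$. We claim that, for large $D$, the rank $s$ of their matrix of values satisfies
\begin{equation}\label{rank}
s\le2g(3h).
\end{equation}
Take a non-zero $s\times s$ minor. It lies in $\fc^s$, so comparing norms shows that its valuation at $\fl$ is at most $s(h+o(1))$. Its rows come from $\mathcal A$. Expanding them in the monomial basis shows that the valuation is at least the sum of the $s$ smallest weights in $\mathcal E$, which is at least $3h(s-g(3h))$. This proves \eqref{rank}.

\emph{Step 2: growth of $g$.} Let $U=25dj$ with $j\ge2n$, and let $B=2w_0|G|$. Given $\mu\in\mathcal E$ of weight less than $U$, replace each of its last $w_0$ coordinates $\mu_i$ by $\lfloor\mu_i/B\rfloor$. The result $\mu'$ lies in $\mathcal E$, and
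\[\sum_i\lceil\mu_i'/t_i\rceil\le n+\sum_i\frac{2n\mu_i}{d(n-i+1)}\le n+\frac U{50d}\le j.\]
By Lemma~\ref{gin}, $\mu'$ is the leading exponent of a product of $j$ elements of $\overline R$. Polynomials with distinct leading exponents in $\mathcal E$ are independent modulo $\fb$. So the products of $j$ elements of $R$ have rank at least $g(U)/B^{w_0}$ on $\mathcal P$. By Lemma~\ref{smallinv}, \eqref{rank} applies to them with $h=2dj$, and $3h<U/4$. Therefore
\[g(U)\le2B^{w_0}g(U/4).\]
Choose an integer $w\le C\lambda^2$ with $4^w\ge2B^{w_0}$. Iterating, we get $g(U)\le C_GU^w$ for $U\ge1$ in any prescribed bounded range, once $D$ is large. Here $C_G$ depends only on $G$.

\emph{Step 3: conclusion.} By \eqref{rank} with $h=d_0t/\eta$, the monomials of degree at most $t$ in $\varphi_1,\dots,\varphi_n$ have rank at most $2C_G(3d_0t/\eta)^w$ on $\mathcal P$. For a suitable $t$ depending only on $G$, this is less than the number of such monomials in $w+1$ variables. So any $w+1$ of the $\varphi_i$ satisfy a non-trivial relation of degree at most $t$ on $\mathcal P$. Hence $\varphi(\mathcal P)$ lies in an algebraic set of dimension at most $w$ and degree $O(1)$. Each $\varphi_i$ takes $O(H^{d_0})$ values on short vectors, so $|\varphi(\mathcal P)|\ll H^{d_0w}$. The points of $\mathcal P$ are isolated in their fibres under $\varphi$, so B\'ezout's theorem gives $|\mathcal P|\ll|\varphi(\mathcal P)|$.
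\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The points $x_\rho$ are distinct, and their number is
\[\ll\ell^{Cn\log n}H^{C\lambda^4}\ll D^{C(\eta\log n+\lambda^4/n)}.\]
As $\log n\le\lambda\le\sqrt n$, the exponent is at most $C\lambda^3/\sqrt n$.
\end{proof}

\subsection{Application to the Hasse norm principle}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{vosk}, it suffices to count the extensions whose Galois group is as in Proposition~\ref{structure}. In case (i), Theorem~\ref{count} gives $O(X^{Cn^{-1/5}})$ of them.

In case (ii), $K$ is cyclic of degree $p$ over a field $F$ of degree $n/p$ with Galois group $G/M$. We have $D:=\Delta(F/k)\le X^{1/p}$, so by Theorem~\ref{count} there are $O(X^{Cn^{-1/5}})$ choices for $F$. A prime of $k$ not dividing $n!$ that ramifies in $K$ but not in $F$ has inertia in $M$. It therefore divides the discriminant at least three times, and there are $O((X/D^p)^{1/3})$ choices for the set of such primes. Given $F$ and this set, class field theory leaves $O(|\mathrm{Cl}_F|X^\epsilon)=O(D^{1/2}X^{\epsilon})$ choices for $K$. Since $p/3>1/2$, each $F$ contributes $O(X^{1/3+\epsilon})$.

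For large $n$ the total is $O(X^{2/5})$. The last assertion follows from \eqref{lower}.
\end{proof}

\section{Results for small $n$}\label{small}

\subsection{Octic extensions}
Hoshi, Kanai and Yamasaki \cite[Table 1]{HKY} list the transitive groups of degree $8$ with $\Sha(G,\Omega)\ne0$. Each of them has blocks of size $2$, except for $\PSL_2(7)$. We bound its contribution by a volume argument.

\begin{proposition}\label{psl}
Let $G=\PSL_2(7)\le S_8$. Then $N(k,G,X)\ll X^{1-\delta}$ for some $\delta=\delta(k)>0$.
\end{proposition}
\begin{proof}
The group $G$ has a $3$-dimensional representation over $\Q(\sqrt{-7})$, and it preserves a Hermitian form. Let $\bH$ be the special unitary group of this form, extended to $k$, with a fixed embedding in a special linear group. It is simply connected, of dimension $8$ and rank $2$. We have $G\subset\bH(k)$, and the normaliser of $G$ in $\bH(\overline k)$ is finite by Schur's lemma. Fix a finite set $S$ of places, containing those above $2,3,5,7,\infty$, outside which $\bH$ has good reduction and $G$ is integral.

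Consider surjections $\rho:\Gamma_k\to G$. Fix the product $\ff$ of the ramified primes outside $S$, of norm $f$. Fix also the restrictions of $\rho$ at the places in $S$ or dividing $\ff$; there are $O(f^\epsilon)$ choices. Since $\alpha(G)=4$, we have $f^4\le X$. So it suffices to show that $O(f^{3-\delta})$ surjections remain, for some $\delta>0$.

Let $\rho_0$ be one of them, and let $\bH_0$ be the inner twist of $\bH$ by $\rho_0$. For each $\rho$ consider the equation
\[s(u)=\rho_0(s)^{-1}u\rho(s)\qquad\text{for all }s.\]
For $s\in\Gamma_{k_v}$ it has a solution $u_{\rho,v}\in\bH(\overline k_v)$. We take $u_{\rho,v}=1$ if $v\in S$ or $v\mid\ff$. Elsewhere Lang's theorem gives an integral solution. By the Hasse principle for simply connected groups \cite[Theorem 6.6]{PR}, there is also a global solution $g_\rho\in\bH(\overline k)$. Put $h_\rho=(g_\rho u_{\rho,v}^{-1})_v\in\bH_0(\mathbb A_k)$.

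Define $U=\prod U_v\subset\bH_0(\mathbb A_k)$ as follows. Outside $S$, let $U_v$ consist of the integral matrices. At one finite place of $S$, take the matrices with entries of absolute value at most $f^\tau$, where $\tau>0$ is small. At the other places of $S$, take a fixed compact neighbourhood of $1$.

For $v\mid\ff$, let $\sigma_v\in G$ generate inertia. By tameness, $U_v$ is the group of $\cO_v$-points of a smooth group scheme whose Lie algebra is the lattice of integral elements of $\operatorname{Lie}\bH_0(k_v)$ \cite[\S3]{Edi}. This lattice has volume $q_v^{-\sum w_i}$, where the eigenvalues of $\operatorname{Ad}\sigma_v$ are $\exp(2\pi\sqrt{-1}\,w_i)$ with $0\le w_i<1$. They are stable under inversion and at least two equal $1$, so $\sum w_i\le3$. Hence $U_v$ has volume at least $(1-q_v^{-1})^8q_v^{-3}$. Also $\bH_0$ is isotropic at every finite place, so the volume at the distinguished place grows like a power of $f$. Thus $U$ has Tamagawa measure $\gg f^{-3+\delta}$, with $\delta>0$ depending on $\tau$.

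The quotient $\bH_0(k)\backslash\bH_0(\mathbb A_k)$ has measure $1$ \cite{Weil}. It remains to show that the sets $h_\rho U$ cover each of its points $O(1)$ times. Suppose that $\gamma h_\rho U$ meets $h_{\rho'}U$, with $\gamma\in\bH_0(k)$, and put $z=g_{\rho'}^{-1}\gamma g_\rho$. Then
\begin{equation}\label{zeq}
s(z)=\rho'(s)^{-1}z\rho(s)\quad(s\in\Gamma_k),\qquad z\in u_{\rho',v}^{-1}U_vU_v^{-1}u_{\rho,v}\quad\text{for all }v.
\end{equation}
So the entries of $z$ have bounded degree and height $O(f^{O(\tau)})$. For $v\mid\ff$, taking $s$ in the inertia group shows that $z$ commutes with $\sigma_v$ modulo a prime above $v$. One element $\sigma\ne1$ serves for a set of primes whose norms multiply to at least $f^{1/168}$. If $\tau$ is small and $f$ is large, the product formula forces $z\sigma=\sigma z$.

Then $G\cap zGz^{-1}$ is non-trivial. It is fixed by $\Gamma_k$, so by \eqref{zeq} it is normal in $\rho'(\Gamma_k)=G$. As $G$ is simple, $z$ normalises $G$. So there are $O(1)$ choices for $z$. Given $\rho$, each determines $\rho'$ and $\gamma$.
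\end{proof}

\begin{proof}[Proof of Theorem~\ref{octic}]
By Proposition~\ref{psl}, we need only count fields $K$ having a quartic subextension $F/k$. We have $N(k,4,X)\ll X^{1+\epsilon}$, by \cite{BSW} for $S_4$ and by class field theory for the other groups. Write $D=\Delta(F/k)$. By Lemma~\ref{quad}, the number of such $K$ whose Galois group has no transposition is
\[\ll\sum_{F:\,D\le X^{1/2}}D^{1/2+\epsilon}(X/D^2)^{1/2+\epsilon}\ll X^{3/4+2\epsilon}.\]

For the remaining $K$, the field $F$ is unique and $\fB(K/k)\cong\fB(F/k)$ by Lemma~\ref{inherit}(ii). This group is $\Z/2$ if $F/k$ has Galois group $V_4$ or $A_4$, and is zero otherwise \cite[Table 1]{HKY}. In the first case, the HNP fails for $K/k$ if the generator vanishes on all decomposition groups, and weak approximation fails if it does not.

For fixed $F$, each alternative is a condition on the completions of $K/F$ above the finitely many primes ramified in $F/k$. By the count of quadratic extensions with local conditions \cite{DW}, each holds for $(c_F+o(1))X$ fields $K$, with some $c_F\ge0$. By Lemma~\ref{quad} the contribution of $F$ is $O(D^{-3/2+\epsilon}X)$, which is summable over $F$. Dominated convergence gives both asymptotic formulae.

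We have $c_1>0$ by Theorem~\ref{converse} and Corollary~\ref{almostall}. For $c_2$, take a biquadratic $F/k$ with decomposition group $V_4$ at some place $v$, and let $K/F$ split above $v$. Over $k_v$ the pullback map of the modules $J$ then has a left inverse, so the generator survives at $v$. Hence $c_2>0$.
\end{proof}

\subsection{The remaining degrees}

\begin{lemma}\label{bl}
Assume \textup{(BL)}. If the transitive group $G\le S_n$ contains no transposition, then $N(k,G,X)\ll X^{1/2+\epsilon}$.
\end{lemma}
\begin{proof}
Fix $m$, on which implied constants may depend, and put $N=mn+|G|$. Let $G^m$ act on $\mathbb P^N$ by permuting $m$ sets of $n$ coordinates and fixing the others. Consider the tangent action of $g\ne1$ at a fixed point. If the point has eigenvalue $1$, then the age is $\ind(g)/2\ge1$. Otherwise each of the $|G|+1$ fixed coordinates contributes at least $1/|G|$ to the age. By the Reid--Tai criterion, $Y=\mathbb P^N/G^m$ has canonical singularities, and the quotient map is \'etale in codimension one.

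Let $\delta$ be the least multiple of $n!$ exceeding $N+1$. The invariant forms of degree $\delta$ have no base point. By Bertini's theorem and adjunction, a general one cuts out a variety of general type in $Y$. Let $Z$ be the variety of pairs $(x,F)$, with $x\in Y$ and $F$ such a form vanishing at $x$.

There is a dense open $Z^\circ\subset Z$ whose fibre over each $F$ has $O(1)$ rational points. To see this, apply (BL) repeatedly to the components of the sets that it produces. (If a component is not geometrically integral, intersect its geometric components instead.) All degrees remain bounded. The process ends with $O(1)$ points, unless it meets a positive-dimensional subvariety that is not of general type. Such subvarieties of the fibres, of bounded degree, form finitely many families. None of these dominates $Z$, because the general member of a covering family in a variety of general type is itself of general type. Let $Z^\circ$ be the complement of the closures of their images.

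Let $\nu$ be the number of $G$-extensions with $X/2<\Delta(K/k)\le X$, where $X$ is large, and put $\kappa=[k:\Q]$. Their rings of integers have successive minima $O(X^{1/2})$. Take $m$ such fields, an integer of size at most $X$ in each, and $|G|$ integers of $k$ of size at most $X$. Their conjugates give $\gg\nu^mX^{\kappa N-m/2}$ points of $Y(k)$ outside any fixed proper closed subset.

The ring of invariants on $\mathbb A^N$ is generated in degree at most $|G|$. So the forms through such a point $x$ are spanned by multiples of the $f-f(x)$, with $f$ a generator, and these have coefficients of size $O(X^{|G|})$. Put $R=X^{|G|+1}$, and let $u$ be the dimension of the space of forms. Of the $O(R^{\kappa u})$ forms over $\cO_k$ with coefficients of size at most $R$, at least a constant times $R^{\kappa(u-1)}X^{-\kappa\delta}$ therefore pass through $x$. For $x$ outside a fixed proper closed subset, at least half of these pairs lie in $Z^\circ$.

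Counting pairs in $Z^\circ$ gives $\nu^mX^{\kappa N-m/2}\ll(RX^\delta)^\kappa$. Hence
\[\nu\ll X^{1/2+\kappa(n!+|G|+2)/m}.\]
Now take $m$ large and sum over dyadic ranges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alln}]
If the Galois group of $K/k$ contains a transposition, then by Lemma~\ref{inherit}(ii) we have $\fB(K/k)\cong\fB(F/k)$ for a proper subextension $F$. This group vanishes because $[F:k]$ is not bad. By Lemma~\ref{bl} there are $O(X^{1/2+\epsilon})$ other extensions, and \eqref{lower} completes the proof.
\end{proof}

\end{document}
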